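\documentclass[12pt]{article}
\usepackage{fullpage,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lm}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\iv}{^{-1}}
\newcommand{\V}{{\cal V}}
\newcommand{\A}{{\cal A}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Pos}{\mathrm{Pos}}
\newcommand{\Rect}{\mathrm{Rect}}
\newcommand{\Null}{\mathrm{Null}}

\begin{document}
\title{Relatively free subgroups of groups\\ with small Dehn functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Higman \cite{Hi} proved that a finitely generated recursively presented group $G$ is a subgroup of a finitely presented group $H$. Birget, Ol'shanskii, Rips and Sapir \cite{BORS} bounded the Dehn function of $H$ in terms of the complexity of the word problem of $G$. For the free group $G=F_m(\V)$ of a variety with verbal Dehn function $f$, Ol'shanskii and Sapir \cite{OS} found an explicit $H$ which contains $G$ without distortion and has isoperimetric function $n^2f(n^2)^2$. A general theorem of Wagner \cite{W2}, based on \cite{CW}, lowers this to $n^4+f(n)^{2+\eps}$. Quadratic bounds are known in special cases, such as free Burnside groups of large exponent \cite{W1}, solvable Baumslag--Solitar groups and lamplighter groups \cite{CT}.

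Here we construct a different explicit group $H$. Its Dehn function is at most $f(n)^2$, and our estimate does not change when $\V$ is multiplied on the left by the variety $\A$ of abelian groups. This gives the optimal, quadratic, bound for all free solvable groups. We also determine, for every variety, the best exponent that any embedding can achieve.

We need some definitions. We write $D_1\preceq D_2$ if $D_1(n)\le CD_2(Cn)$ for some constant $C$. A group {\em has isoperimetric function} $D$ if its Dehn function is $\preceq D$. Call $D:{\bf N}\to[1,\infty)$ {\em admissible} if $D(n)/n^2$ is non-decreasing. Admissible functions are superadditive.

Let $\V$ be defined by a non-trivial law $v(x_1,\dots,x_k)=1$. A word which vanishes in $F_m(\V)$ is freely equal to a product
$$\prod_i u_i\,v(X_{i1},\dots,X_{ik})^{\pm1}u_i\iv .\eqno(1.1)$$
The verbal Dehn function $f(n)$ of \cite{OS} is the least bound for $\sum_{i,j}|X_{ij}|$ that can be met for all such words of length $\le n$, in all ranks. We call an admissible function $g$ a {\em verbal mass function} in rank $m$ if every such word of length $\le n$ in $m$ generators has an expression (1.1) with
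$$\sum_i\Bigl(\sum_j|X_{ij}|\Bigr)^2\le g(n).$$

\begin{theorem}\label{th1} Let $g$ be a verbal mass function of $\V$ in rank $m$. For every $d\ge0$ the group $F_m(\A^d\V)$ embeds quasi-isometrically into a finitely presented group $H(v,m,d)$ with isoperimetric function $g$. The presentation is written explicitly in terms of $v$, $m$ and $d$.
\end{theorem}

{\bf Remark.} Since $f$ is superadditive \cite[Proposition 1.1]{OS}, we have $f(t)/t\le 2f(n)/n$ for $t\le n$. Hence one can always take $g\preceq f^2$. Often $g$ is much smaller. For instance, if $\sum|X_{ij}|=O(n^\alpha)$ can be achieved with words $X_{ij}$ of length $O(n)$, then the theorem gives $n^{\alpha+1}$, where \cite{OS} gives $n^{4\alpha+2}$.
\medskip

The case $v=x_1$ is the following statement.

\begin{cor}\label{solv} Every free solvable group of finite rank embeds quasi-isometrically into an explicit finitely presented group with quadratic isoperimetric function.
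\end{cor}

The general theorems quoted above give no exponent below $4$ for these groups. The exponent $2$ cannot be lowered: a non-cyclic free solvable group contains $\Z^2$, while a group with subquadratic Dehn function is hyperbolic \cite{Ol91}. By Wagner's mass estimate \cite{W1}, the Burnside variety ${\cal B}_e$ has a quadratic verbal mass function if $e\ge2^{48}$ is odd or divisible by $2^9$. So Theorem \ref{th1} also extends his quadratic embedding to the varieties $\A^d{\cal B}_e$.

Our second theorem applies to the free groups of all varieties, and in fact to all finitely generated groups.

\begin{theorem}\label{th2} For a finitely generated group $G$ and a real number $\alpha\ge2$ the following are equivalent.

(a) For every $\eps>0$, $G$ embeds into a finitely presented group with isoperimetric function $n^{\alpha+\eps}$.

(b) The same holds with quasi-isometric embeddings.

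(c) For every $\eps>0$, the word problem of $G$ is accepted in time $O(n^{\alpha+\eps})$ by a non-deterministic Turing machine with one tape.
\end{theorem}

\begin{cor}\label{poly} For every $\eps>0$, a free polynilpotent group of finite rank embeds quasi-isometrically into a finitely presented group with isoperimetric function $n^{2+\eps}$.
\end{cor}

We do not know whether $\eps$ can be removed from Corollary \ref{poly}.

Several ingredients come from earlier work. Measuring a diagram by the sum of squares of the perimeters of its cells, and the name {\em mass}, are taken from Wagner \cite{W1,W2}. His Theorem 1.2 in \cite{W2} is the closest predecessor of Proposition \ref{main}; it needs additional hypotheses about auxiliary machines. The coding of group elements by small cancellation words follows Ol'shanskii \cite{Ol97}. Our group $L$ is a small $S$-machine in the sense of \cite{SBR}, and the last step of the construction is a form of the trick of Higman and Aanderaa \cite{Hi,Aa}.

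\section{Defining relations}

{\bf 2.A. Patterns and masses.} Let $\Psi,\Phi$ be free groups with fixed finite bases. A {\em pattern} is a map $\Psi\to\Phi$ of the form
$$c\mapsto u_0\,\phi_1(c)^{\pm1}u_1\cdots\phi_k(c)^{\pm1}u_k,$$
where the $u_i\in\Phi$ are constants and the $\phi_i$ are homomorphisms. For example, a word in variables $X_1,\dots,X_k$ ranging over $\Phi$ is a pattern: take $\Psi=\Phi*\dots*\Phi$ and let $X_j$ be the $j$-th projection. Every tuple of values is then attained at some $c$ with $|c|=\sum|X_j|$.

A {\em pattern presentation} has a finite set $A$ of generators, and its relators are all the values of finitely many patterns $r:\Psi\to F(A)$. The relator $r(c)$ has {\em mass} $1+|c|^2$. A word is {\em null} if it represents $1$. Its mass is the least total mass of the relators needed to write it as a product of conjugates of relators and their inverses. The presentation {\em has mass $\preceq D$} if null words of length $\le n$ have mass $\le CD(Cn)$.

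We also need a version with infinitely many generators. An {\em indexed presentation} has generators $x_u$, where $u$ runs over a subset ${\cal U}\subseteq\Phi\setminus\{1\}$, and finitely many families of relators
$$x_{\omega_1(c)}^{\pm1}\cdots x_{\omega_k(c)}^{\pm1},\qquad c\in\Psi.$$
Here the $\omega_i$ are patterns with values in ${\cal U}\cup\{1\}$, and $x_1$ is the empty word. The letter $x_u$ has {\em weight} $|u|$. The weight $\|w\|$ of a word is the sum of the weights of its letters, and $\|\gamma\|$ is the least weight of a word representing the element $\gamma$. Masses are defined as before, with weight in place of length.

From now on $D$ is admissible. Implicit constants depend only on the presentations involved.

\begin{lm}\label{convert} A group with a pattern presentation of mass $\preceq D$ has an indexed presentation of mass $\preceq D$ for which $\|\cdot\|$ is the word length.
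\end{lm}

$\Box$ Take $\Phi=F(A)$, ${\cal U}=\Phi\setminus\{1\}$ and the relators $x_ux_{u'}x_{uu'}\iv$ and $x_{r(c)}$. Repeated halving of $u$ turns $x_u$ into the corresponding word in the letters $x_a$, $a\in A$, with mass $O(|u|^2)$. In particular $r(c)$, written in these letters, has mass $O(1+|c|^2)$. $\Box$

\begin{prop}\label{main} Let $\Gamma$ have an indexed presentation of mass $\preceq D$. Then $\Gamma$ embeds into the finitely presented group $H$ defined below, the length $|\cdot|_H$ on $\Gamma$ is bi-Lipschitz equivalent to $\|\cdot\|$, and $H$ has isoperimetric function $D$.
\end{prop}

The proof occupies Sections 3--6.
\medskip

{\bf 2.B. The group $P$.} Take $40$ copies $T_1,\dots,T_{40}$ of $\Phi$, called {\em tapes}. For $u\in\Phi$ let $W(u)=u^{(1)}\cdots u^{(40)}$ be the product of its copies. The group $P$ is generated by the tapes. Its relators are those of $\Gamma$ with every $x_u$ replaced by $W(u)$.

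This is a pattern presentation in which each homomorphism $\phi_i$ takes values in a single tape. For each of its patterns $r$, the word $r(c)r(1)\iv$ is a product of fixed conjugates of the $\phi_i(c)^{\pm1}$. Let $\Psi$ now be the free product of the domains of all these patterns, and extend each $\phi_i$ trivially to the other factors. Multiply the words $r(c)r(1)\iv$ together, and insert trivial homomorphisms where necessary. The result has the form
$$R(c)=\psi_1(c)\psi_2(c)\iv\psi_3(c)\cdots\psi_s(c)^{\pm1},\qquad s\ge4,$$
where the signs alternate, $\psi_1$ and $\psi_2$ are trivial, and each $\psi_i$ is a homomorphism into a conjugate of a tape. The group $P$ is defined by the words $R(c)$, $c\in\Psi$, together with the finite set ${\cal R}_0$ of the words $r(1)$.
\medskip

{\bf 2.C. The list of relations.} Let $\Theta$ be the basis of $\Psi$ and put $N=5(s-1)$. For $1\le j\le N$ define $\tau(j)\in\{1,\dots,s-1\}$ by $\tau(j)\equiv j\pmod{s-1}$. Put
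$$(j^\circ,j^*)=(0,1)\ \hbox{ if } j=1,\qquad (j^\circ,j^*)=(j,j-1)\ \hbox{ if } j>1.$$
The group $L$ has generators $\theta_{i,j}$ ($1\le i\le s$, $0\le j\le N$) and $y_{\theta,j}$ ($1\le j\le N$), where $\theta\in\Theta$. Its relations, for $1\le j\le N$ and $\theta,\theta'\in\Theta$, are
$$\theta_{i,j^*}=\theta_{i,j^\circ}\,y_{\theta,j},\quad [\theta_{i,j^\circ},y_{\theta',j}]=1\qquad\hbox{if } i\in\{\tau(j),\tau(j)+1\};\eqno(2.1)$$
$$\theta_{i,j^*}=\theta_{i,j^\circ}\qquad\hbox{for all other } i.\eqno(2.2)$$
The group $H$ is generated by $L$, by a second copy $\bar L$ of $L$, and by the tapes. Besides the relations of $L$ and $\bar L$ it has the relations
$$r=1\quad(r\in{\cal R}_0);\eqno(2.3)$$
$$[\bar a,b]=1\quad(\bar a \hbox{ a generator of }\bar L,\ b\hbox{ a tape letter});\eqno(2.4)$$
$$\theta_{i,0}=\bar\theta_{i,0}\,\psi_i(\theta),\qquad \theta_{i,N}=\bar\theta_{i,N}.\eqno(2.5)$$

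\section{Tapes}

We parametrize paths by $[0,1]$ with constant speed. Two paths {\em $\delta$-fellow travel} if they are within distance $\delta$ at all times. They have {\em $\delta$-close ends} if this holds at times $0$ and $1$. In a tree, geodesics with $\delta$-close ends $\delta$-fellow travel.

We use the following consequence of \cite[Theorem V.9.3]{LS}, in which lengths are counted in syllables.
\medskip

(SC) {\em If a symmetrized set of relators over a free product satisfies $C'(\lambda)$, $\lambda\le1/6$, then the normal form of every non-trivial element of its normal closure contains more than $(1-3\lambda)|r|-2$ consecutive syllables of a cyclically reduced relator $r$.}

\begin{lm}\label{tapes} (1) The map $x_u\mapsto W(u)$ embeds $\Gamma$ into $P$, and $\|\gamma\|\le|\gamma|_P\le40\|\gamma\|$.

(2) The presentation of $P$ has mass $\preceq D$.

(3) Suppose that each of two paths in the Cayley graph of $P$ is labeled by a reduced word from a tape. If they have $\delta$-close ends, $\delta\ge1$, then they $O(\delta)$-fellow travel.
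\end{lm}

$\Box$ The group $P$ is the quotient of $\Gamma*T_1*\dots*T_{40}$ by the relators $W(u)x_u\iv$, $u\in{\cal U}$, which have $40$ or $41$ syllables. A complete tape syllable, together with the factors containing its neighbors, determines $u$, the orientation of the relator, and the position in it. Hence pieces have at most $3$ syllables, and $C'(1/12)$ holds. So (SC) provides segments of $29$ syllables.

Consider words in the tape letters, of weight $1$, and the letters $x_u$, regarded as abbreviations of $W(u)$. A segment of at least $28$ syllables of a relator contains at least $27$ tape syllables of length $|u|$. The rest of the relator has weight at most $14|u|$. Replacing the segment by the inverse of the rest therefore lowers the weight by at least $13|u|+\|w'\|$, where $w'$ is the subword which represents the $\Gamma$-syllable of the segment, if there is one. The only relation used is $w'=x_u^{\pm1}$ in $\Gamma$.

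(1) A word $z$ of least weight for its value in $P$ has no trivial syllables and no such segments. If its value is an element $\gamma$ of one of the factors, then (SC), applied to $z\gamma\iv$, shows that $z=\gamma$ in the free product. Thus all the factors embed isometrically with respect to weight, and (1) follows.

(2) A non-empty null word has a trivial syllable or a segment as above. In both cases we can lower its weight by some $\delta\ge1$ using mass at most $CD(C\delta)$. Now use the superadditivity of $D$.

(3) Let $a,a'$ be the labels. Then $az=z'a'$, where $z,z'$ are words of least weight, and their weights are at most $\delta$. If $\min(|a|,|a'|)\le3\delta$, both paths have length at most $5\delta$. If $a$, $a'$ and one of $z,z'$ lie in the same tape, then so does the other, by the proof of (1), and we have two geodesics in a tree.

In the remaining case the cyclic normal form of $aza'^{-1}z'^{-1}$ has two tape syllables of length $>\delta$, separating syllables of $z$ from syllables of $z'^{-1}$. All tape syllables of a relator have the same length. So the segment given by (SC) lies in $z$ or in $z'^{-1}$, which is impossible. $\Box$

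\section{Areas in amalgams}

Let $G=A_1*_{C_1}A_2*\dots*_{C_{M-1}}A_M$ be given by a finite presentation. We assume that its generating set is a union of generating sets of the $A_j$, and that the generators of $C_j$ are among those of both $A_j$ and $A_{j+1}$. Vertices and edges of the Bass--Serre tree are identified with cosets.

A path in the Cayley graph gives a {\em walk} through pairs $(p,j)$, $p\in G$, where $(p,j)$ lies over the vertex $pA_j$. A move of the walk either multiplies $p$ by a generator of $A_j$ or its inverse, or changes $j$ by $\pm1$ and so crosses an edge of the tree. A path of length $n\ge 1$ gives a walk with $O(n)$ moves. We obtain the following fact.
\medskip

$(*)$ {\em A path from $p$ to $q$ meets, in their order, all the cosets on the tree geodesic from a coset containing $p$ to a coset containing $q$.}
\medskip

Suppose that for every $\delta\ge1$ certain words in the generators of each $C_j$ are called {\em $\delta$-cores}. We require that they are geodesic in $G$, that they include the empty word, and that their set grows with $\delta$.

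\begin{lm}\label{tree} Assume that the $C_j$ are undistorted in $G$, and that null words in the generators of a single $A_j$ have area $\preceq D$. Assume also the following.

(i) There is $\kappa\ge1$ such that, if $X$ and $X'$ are the first and the last of $\kappa+1$ consecutive edges of a tree geodesic, and $p,q\in X$ are within distance $\delta$ of $X'$, then $p\iv q=z_1zz_2$. Here $z_1,z,z_2$ are words in the generators of the edge group, $z$ is an $O(\delta)$-core, and $|z_1|,|z_2|=O(\delta)$.

(ii) In the Cayley graph of each $A_j$, paths labeled by $\delta$-cores and having $\delta$-close ends $O(\delta)$-fellow travel.

Then $G$ has isoperimetric function $D$.
\end{lm}

$\Box$ A null word gives a closed walk, say with $n$ moves. Root the tree at its starting vertex. An {\em excursion} is a part of the walk which begins by crossing an edge away from the root and ends with the first return across that edge. Two excursions are nested or disjoint. The {\em children} of an excursion $\sigma$ are the maximal excursions properly contained in it. Let $\ell(\sigma)$ be the number of moves of $\sigma$, and choose a longest child $\sigma'$. Write $\sigma^{(i)}$ for the iterates of this choice, and put $\ell(\sigma^{(i)})=0$ if $\sigma^{(i)}$ does not exist.

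The word read along $\sigma$ represents an element of an edge group. We choose a word $z_1zz_2$ for this element, the {\em chord} of $\sigma$, by applying (i) with $\delta=\ell(\sigma)-\ell(\sigma^{(\kappa)})$. If $\sigma^{(\kappa)}$ does not exist, we take a shortest word in the edge group as $z_1$ and leave $z,z_2$ empty. In both cases the chord has length $O(\ell(\sigma))$.

Replace the children of $\sigma$ by their chords, and close up by the chord of $\sigma$. This is a loop in the Cayley graph of one $A_j$. Put $\Delta(\sigma)=\ell(\sigma)-\ell(\sigma^{(\kappa+1)})$. The loop consists of the $O(\Delta(\sigma))$-cores of $\sigma$ and $\sigma'$ and of two paths of length $O(\Delta(\sigma))$. By (ii) it can be cut into $\lceil\ell(\sigma)/\Delta(\sigma)\rceil$ loops of length $O(\Delta(\sigma))$. Since $D$ is admissible, its area is
$$O\bigl(\ell(\sigma)\Delta(\sigma)\,D(Cn)/n^2\bigr).$$
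When all these loops are filled, one loop of length $O(n)$ remains at the root. So it suffices to show that $\sum\ell(\sigma)\Delta(\sigma)=O(n^2)$.

The squares of the lengths of the children of $\sigma$ add up to at most $\ell(\sigma)\ell(\sigma')$. Telescoping gives $\sum\ell(\sigma)(\ell(\sigma)-\ell(\sigma'))\le n^2$. As the map $\sigma\mapsto\sigma'$ is injective,
$$\sum\ell(\sigma)\Delta(\sigma)\le\sum\bigl(\ell(\sigma)^2-\ell(\sigma^{(\kappa+1)})^2\bigr)\le(\kappa+1)\sum\bigl(\ell(\sigma)^2-\ell(\sigma')^2\bigr)\le2(\kappa+1)n^2.\quad\Box$$

\section{Galleries and states}

Let $F=F_1*\dots*F_s$ be a free product of copies of $\Psi$, and let $c_i\in F_i$ be the copy of $c\in\Psi$. Letters of $F_i$ have {\em phase} $i$. For $1\le i<s$ let $\lambda_i:F\to\Psi$ send $c_i$ and $c_{i+1}$ to $c$ and kill the other factors.

In $L$ put $E_j=\langle\theta_{i,j}:\theta,i\rangle$, $Y_j=\langle y_{\theta,j}:\theta\rangle$ and $V_j=\langle E_{j-1},E_j,Y_j\rangle$. The homomorphism $\rho:L\to F$ given by $\theta_{i,j}\mapsto\theta_i$, $y_{\theta,j}\mapsto1$ maps each $E_j$ isomorphically onto $F$. By (2.1) and (2.2),
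$$L=V_1*_{E_1}V_2*\dots*_{E_{N-1}}V_N,$$
and $V_j$ is the free product of $(F_{\tau(j)}*F_{\tau(j)+1})\times Y_j$ and the remaining $F_i$. We identify $Y_j$ with $\Psi$. Each of $E_j,Y_j,V_j$ is the image of a retraction of $L$ sending generators to generators or to $1$. So these subgroups are isometrically embedded.

Let ${\cal T}$ be the tree whose vertices are the left cosets of $E_0,V_1,E_1,\dots,V_N,E_N$, with $pV_j$ joined to $pE_{j-1}$ and $pE_j$. This is the subdivided Bass--Serre tree with the cosets of $E_0$ and $E_N$ added as leaves, and $(*)$ holds for it. If $X$ is a coset of some $E_j$ and $t\in F$, we write $X(t)$ for the point of $X$ with $\rho$-image $t$.

A {\em gallery} is the sequence $X_0,\dots,X_k$ of cosets of the groups $E_j$ on a geodesic of ${\cal T}$. Each {\em step} $(X_{\nu-1},X_\nu)$ passes through a coset of some $V_j$, and $\tau(j)$ is its {\em type}. The step is a {\em plain reflection} if both cosets are cosets of $E_{j^\circ}$, a {\em twisted reflection} if both are cosets of $E_{j^*}$, and a {\em transit} otherwise. The index $j$ changes by $\pm1$ from one step to the next. It keeps its direction after a transit and turns back after a reflection.

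Suppose that every coset of a gallery passes within distance $\delta\ge1$ of each of two points $p,q$. Let $I$ be the segment $[\rho(p),\rho(q)]$ in the Cayley tree of $F$ with $5\delta$ edges removed at each end. If $p$ or $q$ lies in all the cosets, we need not remove anything at that end. Let $h$ be the label of $I$. We call a word {\em short} if its length is $O(\delta)$. To {\em trim} $I$ is to remove short pieces at its ends. If $I$ is empty, then $d(p,q)=O(\delta)$ and all the estimates below are trivial.

\begin{lm}\label{states} For a step $(X,X')$ through a coset of $V_j$, of type $i$, and for $t\in I$, the {\em state} $\xi(t)=X(t)\iv X'(t)$ belongs to $Y_j$. (For a transit we order the pair so that $X$ is the coset of $E_{j^\circ}$.) The states at the ends of $I$ are short. A letter $a$ of phase $i$ or $i+1$ changes $\xi$ into
$$\xi\lambda_i(a)\ \hbox{(transit)},\qquad \xi\ \hbox{(plain reflection)},\qquad\lambda_i(a)\iv\xi\lambda_i(a)\ \hbox{(twisted reflection)}.$$
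At both ends of a letter of any other phase, $\xi=1$.
\end{lm}

$\Box$ Both $X(\rho(p))$ and $X'(\rho(p))$ are within $2\delta$ of $p$, and similarly for $q$. After a translation, $X,X'\subset V_j$. View $V_j$ as a multiple HNN extension of $Y_j$ with stable letters $\theta_{i,j^\circ}$. The maps $t\mapsto X(t)Y_j$ and $t\mapsto X'(t)Y_j$ send $[\rho(p),\rho(q)]$ to geodesics in the tree of this extension, with $4\delta$-close ends. So for $t\in I$ we have $X(t)Y_j=X'(t')Y_j$ for some $t'$. Applying $\rho$ gives $t'=t$. At the ends of $I$ we have $|\xi|\le14\delta$. The three formulas follow from (2.1). For a letter $a$ of another phase, $a\iv Y_ja\cap Y_j=1$. $\Box$
\medskip

The states at the ends remain short after trimming. We record four consequences of the lemma.

{\bf (A)} {\em If the gallery has a reflection of type $i$, then $h\in F_i*F_{i+1}$.} Indeed, the two cosets of a reflection are disjoint, so its state is never trivial.

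{\bf (B)} {\em If the gallery has a transit of type $i$, and one of the phases $i,i+1$ is absent from $h$, then trimming removes the other.} Indeed, a syllable $c_l$ of the other phase multiplies the state by $c\ne1$, and the state is trivial at each of its ends interior to $I$. So this syllable is the first or the last one, and it is short.

{\bf (C)} {\em If $h\in F_i*F_{i+1}$ and there are transits of all types other than $i$, then $h$ has only one phase after trimming. If there is also a transit of type $i$, then $h$ is short.} Apply (B) to the type $i+1$ or $i-1$, and then to the type $i$.

{\bf (D)} {\em If $h$ has one phase, then the state of a twisted reflection is short throughout $I$, and after trimming $h$ is a power of a short cyclically reduced word.} Indeed, let $\xi\ne1$ be the initial state. For $c\in\Psi$, the length $|c\iv\xi c|$ is the translation length of $\xi$ plus twice the distance from $c$ to the axis of $\xi$. So the translation length is $O(\delta)$, and both ends of the geodesic $[1,\lambda_i(h)]$ are within $O(\delta)$ of the axis.

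\begin{lm}\label{quadL} The group $L$ has quadratic isoperimetric function.
\end{lm}

$\Box$ The groups $V_j$ have this property. We apply Lemma \ref{tree}, taking as cores the reduced words of one phase.

A gallery of $2N+2$ steps has at least two reflections. Consider two successive ones. If their types differ, then $h$ has at most one phase by (A). If their types agree, their indices $j$ are distinct and congruent modulo $s-1$. Then transits of all other types lie between them, and (A) and (C) apply. This proves (i).

For (ii), let two cores lie in cosets $X,X'$ inside $V_j$. These cosets are isometrically embedded trees. So we may assume that $X\ne X'$, and it is enough to show that the state of the step $(X,X')$ is short throughout $I$. Since $h$ has one phase, either the state is constant, or (D) applies, or $h$ is short by (B). $\Box$
\medskip

Put $\beta_l(c)=c_1c_2\iv c_3\cdots c_l^{\pm1}$, with $\beta_0(c)=1$, and let $B=\langle\beta_s(c):c\in\Psi\rangle$. By (2.1) and (2.2), the copies of $\beta_l(c)$ in $E_{j^*}$ and $E_{j^\circ}$ satisfy
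$$\beta_l(c)^*=\beta_l(c)^\circ\,\lambda_{\tau(j)}(\beta_l(c)).\eqno(5.1)$$
The last factor is $c^{\pm1}$ if $\tau(j)=l$, and is $1$ otherwise. In particular all copies of $\beta_s(c)$ coincide, and we regard $B$ as a subgroup of every $E_j$. A {\em block} is a gallery $\gamma E_j,\gamma E_{j+1},\dots,\gamma E_{j+s-1}$. It consists of one transit of each type.

\begin{lm}\label{block} The intersection of the cosets of a block is $\gamma B$. If all of them pass within distance $\delta$ of a point $q$, then $d(q,\gamma B)=O(\delta)$.
\end{lm}

$\Box$ Take $\gamma=p=1$, and remove nothing from $I$ at this end. The state of type $i$ at $t\in I$ is $\lambda_i(t)$. We claim that a point $t\in I$ adjacent to a letter of $h$ of phase $l$ has the form
$$t=b\,\beta_{l-1}(c)\,e_l,\qquad b\in B,\quad c,e\in\Psi.\eqno(5.2)$$
If $l=1$, then $c$ is arbitrary. If $l=s$, we may assume that $e=1$, because $\beta_{s-1}(c)e_s=\beta_s(c)\beta_s(c')\iv\beta_{s-1}(c')$ for a suitable $c'$. The states of types $l-1$ and $l$ at the point (5.2), when these types exist, are $c^{\pm1}e$ and $e$.

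The claim holds at $t=1$ and persists along a syllable. Let the next letter have phase $l'\ne l$. If $l'<l$, then $e=1$ by Lemma \ref{states}, so $t=b\beta_{l-1}(c)$. If $l'>l$, then the state of type $l-1$ is trivial, so $t=b\beta_l(c)$; for $l=1$ we choose $c=e$. If $|l-l'|>1$, both states are trivial and $t\in B$. In each case $t$ has the form (5.2) for $l'$, which proves the claim.

At the last point of $I$ the states are short, so $c$ and $e$ can be taken short. Hence $d(q,B)=O(\delta)$. If $q$ lies in all the cosets, we remove nothing at its end either. The final states are then trivial, and $q\in B$. $\Box$
\medskip

Let $K=\langle E_0,E_N\rangle$. The cosets of $E_0$ and $E_N$ will be called {\em end cosets}. From now on a {\em $\delta$-core} is a reduced word of one of three kinds:
\begin{itemize}
\item a word of $E_N$ whose phases lie in some pair $\{i,i+1\}$;
\item a word of $E_0$ whose phases lie in $\{1,2\}$;
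\item a power of a cyclically reduced word of $E_0$ which has one phase and length $\le\delta$.
\end{itemize}

\begin{lm}\label{ends} Let $X\ne X'$ be end cosets, and let $p,q\in X$ be within distance $\delta$ of $X'$. Suppose that $X\cap X'=\emptyset$, or that $\rho(p\iv q)$ lies in some $F_i*F_{i+1}$. Then $d(X(t),X'(t))=O(\delta)$ on $[\rho(p),\rho(q)]$, and trimming makes $p\iv q$ an $O(\delta)$-core.
\end{lm}

$\Box$ By $(*)$, Lemma \ref{states} applies to the gallery from $X$ to $X'$. There is nothing to prove if $h$ is short.

First suppose that the gallery has no reflections, so that it consists of $N$ transits. We show that $h$ is short. By (C) we may assume that $X\cap X'=\emptyset$.

Suppose that $h$ has a syllable $e_l$ with $1<l<s$ which is neither first nor last. It multiplies the states of types $l-1$ and $l$ by $e\ne1$. Therefore its two neighbors have phases $l-1$ and $l+1$. At its end $t$ adjacent to phase $l+1$, all states of type $l$ have the same value $e^{\pm1}$, and all other states are trivial. Choose $c$ so that $\lambda_l(\beta_l(c))$ is this value. By (5.1), all the cosets of the gallery have the same point over $t\beta_l(c)\iv$. This contradicts $X\cap X'=\emptyset$.

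Thus a syllable of phase $1<l<s$ is first or last. If it is the only syllable, it is short by (B). Otherwise it is short because one of the types $l-1,l$ has trivial state at its inner end. After trimming, only the phases $1$ and $s$ remain, and (B) removes them too.

Now let the first reflection be the $k$-th step. If $k\ge s$, then $h$ is short by (A) and (C). If $k=1$, this step is the whole gallery, because end cosets are leaves. It is a plain reflection, so its state is constant, and $h$ is a core by (A).

Let $1<k<s$, and let $X$ be a coset of $E_0$. The reflection is twisted and has type $k$. By (A), and by (B) for the type $k-1$, trimming leaves only the phase $k+1$. We may assume that $h$ is still non-empty. Then all states of types less than $k$ are trivial. So there is no second reflection, the gallery returns by transits to a coset of $E_0$, and $X(t)\iv X'(t)$ is the state of the reflection. Now (D) gives both assertions. If $X$ is a coset of $E_N$, the same argument leaves only the phase $s-k$, and the reflection is plain. $\Box$

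\begin{lm}\label{K} (1) $K=E_0*_BE_N$, and $K$ is undistorted in $L$.

(2) Let $p,q$ lie in a left coset of $K$ in $L$, within distance $\delta$ of another left coset of $K$. Then $p\iv q=z_1zz_2$, where $z$ is an $O(\delta)$-core and $z_1,z_2\in K$ are short.

(3) In $L$, paths labeled by $\delta$-cores and having $\delta$-close ends $O(\delta)$-fellow travel.
\end{lm}

$\Box$ (1) The segment $\Sigma$ of ${\cal T}$ from $E_0$ to $E_N$ consists of five blocks $\Sigma_1,\dots,\Sigma_5$. By Lemma \ref{block} each of them has stabilizer $B$. Hence $\Sigma\cap e\Sigma$ is a proper part of $\Sigma_1$ for $e\in E_0\setminus B$, and a proper part of $\Sigma_5$ for $e\in E_N\setminus B$.

Write an element of $E_0*_BE_N$ as $q=e_1\cdots e_k$, where the factors lie alternately in $E_0$ and $E_N$, $e_1,e_k\in E_0$, and $e_2,\dots,e_{k-1}\notin B$. Put $\gamma_l=e_1\cdots e_l$. The geodesic $S$ from $E_0$ to $qE_0$ is obtained by concatenating the segments $\gamma_l\Sigma$, $0<l<k$, and removing the overlaps. It contains all their middle parts $\gamma_l(\Sigma_2\cup\Sigma_3\cup\Sigma_4)$, separated by edges from translates of $\Sigma_1$ or $\Sigma_5$. So $q\ne1$ in $L$ when $k>1$, which proves that $K$ is the amalgam.

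By $(*)$, a shortest path from $1$ to $q$ in $L$ crosses the blocks $\gamma_l\Sigma_3$ along successive subpaths. Let $\delta_l\ge0$ be their lengths. By Lemma \ref{block}, the $l$-th subpath starts within $O(\delta_l)$ of a point of $\gamma_lB$. These points split $q$ into factors from $E_0\cup E_N$ of total length $O(|q|_L)$.

(2) Let $p=1$, keep the above notation, and let $p',q'$ be the nearby points of the other coset. Let $S'$ be the geodesic from $p'E_0$ to $q'E_0$. No block $\gamma_l\Sigma_a$ with $2\le a\le4$ lies in $S'$. Otherwise, by the description of $S'$ in (1), it would equal $\gamma'\Sigma_a$ with $\gamma'\in p'K$, and then $\gamma_l\iv\gamma'\in B$.

The geodesic $S$ consists of an initial part contained in $[E_0,p'E_0]$, a possibly empty part contained in $S'$, and a final part contained in $[q'E_0,qE_0]$. So for each $l$, one of the three middle blocks of $\gamma_l\Sigma$ lies in the initial or the final part. By $(*)$ and Lemma \ref{block}, $\gamma_lB$ is within $O(\delta)$ of $p$ or of $q$. Since $\gamma_0=p$ and $\gamma_k=q$, there is an $l$ such that $\gamma_{l-1}B$ is near $p$ and $\gamma_lB$ is near $q$. Both sets lie in one end coset $X\subset K$. In the same way $p'$ and $q'$ are within $O(\delta)$ of an end coset $X'\subset p'K$. As $X\cap X'=\emptyset$, Lemma \ref{ends} and (1) finish the proof.

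(3) Each path is a geodesic in an end coset, and end cosets are trees. If the two cosets differ, apply Lemma \ref{ends}. $\Box$

\section{Upper bounds for areas in $H$}

{\large Proof of Proposition \ref{main}.} $\Box$ By Lemma \ref{quadL}, the copies of $\beta_s(c)$ in $E_0$ and $E_N$ can be transformed into each other with $O(|c|^2)$ relations, and the same is true in $\bar L$. By (2.4) and (2.5), the first copy equals its barred copy times $R(c)$, while the second equals its barred copy. Thus $R(c)$ is null in $H$ and has area $O(|c|^2)$. By Lemma \ref{tapes}(2), null words of $P$ have area $\preceq D$ in $H$.

By Lemma \ref{K}(1) there is a homomorphism $\pi:K\to P$ with $\pi(\theta_{i,0})=\psi_i(\theta)$ and $\pi(E_N)=1$. Since the relations of $P$ hold in $H$, we obtain
$$H=L*_K(\bar L\times P),$$
where $z\in K$ is identified with $(\bar z,\pi(z))$. We include the generators of $K$ among those of the second factor. Killing $P$ and erasing the bars is a retraction $H\to L$, so $K$ is undistorted in $H$.

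Take a word of length $n$ representing an element of $P$, and root the tree at $\bar L\times P$. Replace the maximal excursions by shortest words of $K$, and project to $P$. The resulting word has length $O(n)$. Together with Lemma \ref{tapes}(1), this proves the assertions about $\Gamma$.

It remains to check the hypotheses of Lemma \ref{tree}. Null words of both factors have area $\preceq D$, by Lemma \ref{quadL}, the relations (2.4), (2.5), and the first paragraph.

For (i) take $\kappa=2$, and let $X=X_0,X_1,X_2$ be the consecutive edges. Two of them lie in one coset of $L$, on which the retraction is injective. So the image of $X_1$ or of $X_2$ is a coset of $K$ in $L$ different from the image of $X_0$. By $(*)$ it passes within $\delta$ of the images of $p$ and $q$. The retraction fixes $p\iv q\in K$, so Lemma \ref{K}(2) applies.

Condition (ii) holds in $L$, and for the projections to $\bar L$, by Lemma \ref{K}(3). The projection of a $\delta$-core to $P$ is either a constant path or a path labeled by $\psi_i(z_0)^k$ with $|z_0|\le\delta$. Write $\psi_i=u\phi u\iv$, where $\phi$ takes values in a tape. Up to a translation, the projection at time $t\in[0,1]$ is within $O(\delta)$ of $u\phi(z_0)^{\lfloor tk\rfloor}$. Hence it $O(\delta)$-fellow travels the reduced tape path from $u$ to $u\phi(z_0)^k$. So (ii) for $\bar L\times P$ follows from Lemma \ref{tapes}(3). $\Box$

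\section{The embeddings of wreath products}

\begin{prop}\label{wreath} If $Q$ has a pattern presentation of mass $\preceq D$, then so does the restricted wreath product $\Z^m\wr Q$.
\end{prop}

$\Box$ Let $A$ be the set of generators of $Q$, and let $S$ be a basis of $\Z^m$. Put $\Psi=F(A\cup S_1\cup S_2)$, where $S_1,S_2$ are copies of $S$. Define four homomorphisms $\Psi\to F(A\cup S)$ which fix $A$. The map $\phi$ sends both copies onto $S$. For $i=1,2$, the map $\phi_i$ sends $S_i$ onto $S$ and kills the other copy. The map $\phi_0$ kills both. To the relations of $Q$ we add the family
$$\phi(c)=\phi_1(c)\,\phi_0(c)\iv\phi_2(c).\eqno(7.1)$$
These relations hold in the wreath product. They include $u'u=uu'$ for all words $u,u'$ which become freely trivial when $S$ is killed: take $c=u'u$ with $u$ written in $S_1$ and $u'$ in $S_2$. So we have a presentation of $\Z^m\wr Q$.

Put $Q'=Q*F(S)$. Words null in $Q'$ have mass $\preceq D$, as one sees by deleting trivial syllables. An element of the kernel of $Q'\to Q$ of length $\ell$ is represented by a word of length $\le2\ell$ which becomes freely trivial when $S$ is killed. Hence:
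\medskip

$(**)$ {\em If a word of length $O(\ell)$ is equal in $Q'$ to a commutator of two elements of this kernel of length $O(\ell)$, then its mass is $O(D(C\ell))$.}
\medskip

Let $w=w_1\cdots w_n$ be null in $\Z^m\wr Q$. Allowing empty letters, we assume that $n$ is a power of $2$. Let $p_i\in Q$ be the image of $w_1\cdots w_i$. The positions of the $S$-letters split into pairs $(a,b)$ with $w_a=w_b\iv$ and $p_a=p_b$. We regard the set $\Pi$ of these pairs as a set of points in the square $[0,n]^2$. We may assume that it is non-empty.

Label the edges of the integer grid by elements of $Q'$ as follows.
\begin{itemize}
\item The edge from $(x-1,y)$ to $(x,y)$ gets $w_x$ if $w_x$ is not an $S$-letter, or if $(x,b)\in\Pi$ for some $b>y$.
\item The edge from $(x,y-1)$ to $(x,y)$ gets $(p_x\iv p_y)w_y(p_x\iv p_y)\iv$ if $(a,y)\in\Pi$ for some $a\le x$.
\item All other edges get $1$.
\end{itemize}
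In the wreath product these labels are the increments of the function
$$(x,y)\ \mapsto\ \Bigl(\prod_{(a,b)\in\Pi,\ a\le x,\ b>y}p_aw_ap_a\iv\Bigr)p_x .$$
So the label of every closed path is null there.

We now take a Whitney decomposition of the square. Starting with the whole square, cut a square of side $\ell>1$ into four whenever its sup-distance from $\Pi$ is at most $\ell$. Call the final squares {\em faces}. Every point of a face of side $\ell$ is within $4\ell$ of $\Pi$. If $\ell>1$, every point of it is at distance more than $\ell$ from $\Pi$. Hence the sides of adjacent faces differ by a factor of at most $2$, and the corners of the faces divide the boundary of each face into at most $8$ segments.

If a grid point $(x,y)$ is within $4\ell$ of $(a,b)\in\Pi$, then $p_x\iv p_y=(p_x\iv p_a)(p_b\iv p_y)$ has length at most $8\ell$. The label of the vertical segment from $(x,y)$ to $(x,y')$ is $(p_x\iv p_y)w'(p_x\iv p_{y'})\iv$, where $w'$ is $w_{y+1}\cdots w_{y'}$ with some $S$-letters deleted. So all segments on the boundary of a face of side $\ell$ have labels of length $O(\ell)$ in $Q'$. Write a shortest word for its label on each segment.

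A unit face now carries a null word of bounded length, and hence of bounded mass. A larger face contains no point of $\Pi$. Therefore its bottom and top have the same label $U\in Q'$, and its left and right sides have labels $U'$ and $q\iv U'q$, where $q\in Q$ is the image of $U$. Its boundary label in $Q'$ is
$$(Uq\iv)\,U'\,(Uq\iv)\iv U'^{-1},$$
and $(**)$ applies. The squares of the sides of the faces add up to $n^2$. Since $D$ is admissible, the word on the boundary of $[0,n]^2$ has mass $O(D(Cn))$.

Let $c\in\Psi$ be $w$ with the letter $w_a$ of each pair written in $S_1$ and the letter $w_b$ in $S_2$. In $Q'$ we have $\phi_0(c)=1$. The bottom and right sides of the square have labels $\phi_1(c)$ and $\phi_2(c)$, and the other two sides have label $1$. The boundary word has length $O(n)$. So one relation (7.1) and one equality of length $O(n)$ in $Q'$ convert it into $\phi(c)=w$. $\Box$
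\medskip

{\large Proof of Theorem \ref{th1}.} $\Box$ The pattern $v(X_1,\dots,X_k)$ gives a presentation of $Q_0=F_m(\V)$ of mass $\preceq g$. Put $Q_{d+1}=\Z^m\wr Q_d$. By Proposition \ref{wreath} every $Q_d$ has an explicit pattern presentation of mass $\preceq g$.

For a normal subgroup $U$ of a free group $F(A)$ of rank $m$, the Magnus embedding $F(A)/[U,U]\to\Z^m\wr(F(A)/U)$ is quasi-isometric \cite{Sa,Va}. Also, if $G$ is undistorted in $Q$, then $\Z^m\wr G$ is undistorted in $\Z^m\wr Q$: a path in $Q$ which visits a given subset of $G$ and has its ends in $G$ can be replaced by such a path in $G$ of comparable length. By induction $F_m(\A^d\V)$ embeds quasi-isometrically into $Q_d$. Let $H(v,m,d)$ be the group obtained from $Q_d$ by Lemma \ref{convert} and Proposition \ref{main}. $\Box$

\section{The best exponent}

We write $\tilde O$ for bounds up to a power of $\log n$.

\begin{lm}\label{lower} If a finitely presented group has isoperimetric function $n^\alpha$, $\alpha\ge2$, then its word problem is accepted by a non-deterministic one-tape machine in time $\tilde O(n^\alpha)$.
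\end{lm}

$\Box$ By van Kampen's lemma, a non-empty word $w$ is null if and only if a sphere can be glued from one polygon labeled by $w$ and polygons labeled by relators and their inverses, sides with inverse labels being identified in pairs. If $|w|=n$, then $O(n^\alpha)$ polygons suffice.

The machine keeps a stack of lists, each describing a partly glued collection of polygons. For every free side the list holds a record of $O(\log n)$ bits: its name, its label, the next free side along the boundary, and the name of its component. Counters at the top of the stack supply new names and count polygons, glued edges, completed vertices and components. The machine may push a relator polygon, unite the two top lists, or glue two sides in the top list. A gluing takes a bounded number of passes over that list. At the end it adds the polygon $w$ and glues the remaining sides. It accepts if the surface is closed and connected and has Euler characteristic $2$. Thus only null words are accepted.

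Let $w$ be null. The adjacency graph of the relator polygons is planar and has bounded degree. By \cite{LT}, such a graph with $M$ vertices splits into two parts of comparable size after removal of $O(\sqrt M)$ edges. Splitting repeatedly, we get a binary tree of depth $O(\log n)$ with a set $S_\mu$ of removed edges at each node $\mu$. Add a top node whose set consists of the edges of $w$. Then $\sum|S_\mu|^2=\tilde O(n^\alpha)$.

Let the machine glue along this tree in depth-first order. At a node $\nu$ it spends time $\tilde O((1+\sum_\mu m_{\mu\nu})^2)$. Here $\mu$ runs over $\nu$ and its ancestors, and $m_{\mu\nu}$ counts the sides of polygons of $\nu$ that belong to edges of $S_\mu$. For fixed $\mu$, the numbers $m_{\mu\nu}$ with $\nu$ on one level add up to at most $2|S_\mu|$. By the Cauchy--Schwarz inequality the total time is $\tilde O(n^\alpha)$. $\Box$

\begin{prop}\label{upper} Let $T$ be admissible, and let the word problem of $G=\langle A\rangle$ be accepted by a non-deterministic one-tape machine simultaneously in time $O(T)$ and space $O(\sqrt T)$. Then for every $\eps>0$, $G$ embeds quasi-isometrically into a finitely presented group with isoperimetric function $D=T^{1+\eps}$.
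\end{prop}

$\Box$ We describe computations by rules of inference, and then turn the rules into an indexed presentation. Cutting a computation along short crossing sequences is a classical device; see \cite{Pa}.
\medskip

{\bf 1. Rules.} Attaching the state to the scanned letter, we regard the machine as a finite set of commands $ab\to a'b'$ on words in a finite alphabet. The alphabet contains a copy $A'$ of $A\cup A\iv$, a blank $\sqcup$, and letters $q_0,q_1$. Let $\chi:F(A')\to F(A)$ be the natural map. We may assume that, for a positive word $w$ in $A'$, the word $\chi(w)$ is null if and only if some $q_0w\sqcup^i$ can be rewritten into some $q_1\sqcup^j$. The time and space bounds are preserved.

A quadruple $(u,u',l,r)$ of positive words, with $u$ non-empty, is a {\em rectangle} if $u$ can be changed into $u'$ by moves of three kinds. An inner move applies a command. A left move changes the first letter from $b$ to $b'$, and a right move changes the last letter from $a$ to $a'$, according to a command $ab\to a'b'$. The words $l$ and $r$ list the names of the commands used in the left and right moves. Rectangles can be stacked when the $u'$ of one is the $u$ of the next. They can be put side by side when the $r$ of one is the $l$ of the next: interleave the moves so that those on the common side are simultaneous.

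Let $\Phi_0$ be the free group on the alphabet, the names of the commands, and a letter $\zeta$. Let $\nu$ be its endomorphism sending every basis letter to $\zeta$. The {\em statements} are $\Pos(z)$ and $\Rect(u,u',l,r,z)$, with arguments in $\Phi_0$, and $\Null(u)$ with $u\in F(A)$. Fix an integer $k\ge3$ with $k^{2\eps}\ge35$. There are finitely many rules.

(R1) $\Pos(1)$ is an axiom, and $\Pos(z)$ implies $\Pos(z^3\zeta^i)$ for $i=0,1,2$.

(R2) $\Rect(u,u',l,r,\zeta)$ is an axiom for every rectangle with $|u|\le2$ and at most one move.

(R3) Arrange between $1$ and $5k^2$ quadruples $(u_i,u_i',l_i,r_i)$ in columns. Require that they can be formally stacked in each column, and that the product of the $r_i$ in a column equals the product of the $l_i$ in the next column. Let $(u,u',l,r)$ be the composite quadruple. Then all the $\Rect(u_i,u'_i,l_i,r_i,z)$, together with $\Pos(z^{5k}\nu(uu'lr)\iv)$, imply $\Rect(u,u',l,r,z^k)$.

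(R4) For $w\in F(A')$ and $b,b'\in\langle\sqcup\rangle$, $\Rect(q_0wb,q_1b',1,1,z)$ implies $\Null(\chi(w))$.

In (R3) we identify the variables which stacking makes equal, and we solve each equation between columns for the first $l_i$ of the right column. After this, the arguments in every rule are patterns in independent variables ranging over free groups.

By induction, the derivable statements $\Pos(z)$ are those with $z=\zeta^j$, $j\ge0$. In a derivable statement $\Rect(u,u',l,r,z)$ we have $z=\zeta^{k^d}$ for some $d\ge0$, and the quadruple is a rectangle of total length at most $5k^d$. Hence $\Null(u)$ is derivable only if $u$ is null.

Conversely, consider a rectangle with at most $k^{2d}$ moves, $|u|\le2k^d$ and $|l|+|r|\le k^d$. We claim that it is derivable with $z=\zeta^{k^d}$. For $d=0$ this is (R2). For $d>0$ put $t=k^{d-1}$. Divide the gaps between the letters of $u$ into groups of $t$ consecutive gaps, ignoring an incomplete last group. In each group cut at a gap where the fewest commands are applied. At most $k^2t$ commands are applied at the cuts. We obtain at most $2k$ columns of width at most $2t$. Together they have at most $2k^2t^2$ moves, of which at most $2k^2t+kt$ are left or right moves. Cut each column whenever $t^2$ moves, or $t$ left and right moves, have accumulated since the last cut. This gives at most $4k^2+3k\le5k^2$ rectangles, and the claim follows by induction and (R3). So for every null $u$ the statement $\Null(u)$ is derivable; for $u\ne1$ we may use a $d$ with $k^{2d}=O(T(|u|))$.

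Define the {\em cost} of a derivation recursively as $1+\ell^2+7\sum c_i$. Here $\ell$ is the total length of the values of the variables in its last rule, and the $c_i$ are the costs of the derivations of the premises. Since $7<3^2$, $\Pos(\zeta^j)$ has a derivation of cost $O(1+j^2)$. The variables of (R3) are arguments of its premises. So {\em every} derivable statement $\Rect(\dots,\zeta^{k^d})$ has a derivation of cost at most $c(d)$, where
$$c(d)\le O(k^{2d})+35k^2c(d-1),\qquad\hbox{whence}\quad c(d)=O(k^{2d(1+\eps)}).$$
Thus every derivable statement with arguments of total length $n\ge1$ has a derivation of cost $O(D(n))$.
\medskip

{\bf 2. The group.} The group $\Gamma$ has generators $x_u=x_{\Null(u)}$ for $1\ne u\in F(A)$, and $x_\sigma$ for all statements $\sigma$ of the other two kinds. For every instance $J$ of a rule it also has generators $t_{J,i,j}$, where $i$ numbers the premises and $1\le j\le7$. We index $x_\sigma$ and $t_{J,i,j}$ by a letter naming the sort of the generator, followed by the arguments of $\sigma$ or the values of the variables of $J$, written in separate copies of the alphabet. The relations are $x_ux_{u'}=x_{uu'}$ and, for each instance $J$ with premises $\sigma_i$ and conclusion $\sigma$,
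$$x_\sigma=\prod_i\prod_{j=1}^7t_{J,i,j}\,x_{\sigma_i}\,t_{J,i,j}\iv.\eqno(8.1)$$
This is an indexed presentation. If $\sigma$ is derivable, then $x_\sigma$ is null, and its mass is at most the cost of a derivation, hence $O(D(\|x_\sigma\|))$. By halving, as in Lemma \ref{convert}, words in the letters $x_u$ that are null in $G$ also have mass $\preceq D$.

Erase the letters of all derivable statements. Then $\Gamma$ becomes a quotient of the free product of $G$ and the infinite cyclic groups on the remaining $x_\sigma$ and $t_{J,i,j}$. A relator (8.1) disappears if all its premises are derivable. Otherwise it consists of $M\ge7$ triples $txt\iv$ and at most one more syllable. The letters $t$ of different triples are different, and they occur in no other relator. A complete syllable and the factors containing its two neighbors therefore determine the relator, its orientation, and the position in it. So pieces have at most $2$ syllables, and $C'(1/10)$ holds.

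The complement of a segment given by (SC) has fewer than $0.9M+2.3$ syllables. At most two of any three consecutive syllables are $t$-letters. So the complement contains fewer than $0.6M+2.2<M$ of the $2M$ $t$-letters. These letters all have the same weight $\ell$, and the $x$-letters in (8.1) have total weight $O(\ell)$.

Multiply the weights of all $t$-letters by a large constant. Replacing the segment by the inverse of its complement then lowers the weight by some $\delta\ge\ell+\|w'\|$, where $w'$ represents the $G$-syllable of the segment, if there is one. This uses (8.1), boundedly many erased letters, and one equality in $G$, with total mass $O(D(C\delta))$. Deleting a trivial syllable, or the letter of a derivable statement, satisfies the same estimate. As in Lemma \ref{tapes}(2), $\Gamma$ has mass $\preceq D$.

Finally let $z$ be a word of least weight representing $\gamma\in G$. If $z\gamma\iv$ were non-trivial in the free product, it would contain a segment as above. Apart from a possible last $G$-syllable, this segment would lie in $z$, and we could lower the weight of $z$. So $z=\gamma$ in the free product. Thus $G$ embeds into $\Gamma$, and $\|\cdot\|$ is bi-Lipschitz equivalent on $G$ to the word length. Proposition \ref{main} completes the proof. $\Box$
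\medskip

{\large Proof of Theorem \ref{th2}.} $\Box$ Clearly (b) implies (a). Rewriting a word of $G$ in the generators of a larger group takes time $O(n^2)$ on one tape, so (a) implies (c) by Lemma \ref{lower}. By a theorem of Li\'skiewicz and Lory\'s \cite{LL}, a non-deterministic one-tape machine with time bound $T(n)\ge n^2$ can be simulated by such a machine simultaneously in time $O(T)$ and space $O(\sqrt T)$. We need this only for rational powers of $n$. So (c) implies (b) by Proposition \ref{upper}. $\Box$
\medskip

{\large Proof of Corollary \ref{poly}.} $\Box$ By Proposition \ref{upper} it suffices to solve the word problem on one tape in time $\tilde O(n^2)$ and space $\tilde O(n)$. We use a recursion of the kind found by Kir\'aly and Oberhauser for signatures of paths \cite{KO}.

Let $U$ be a normal subgroup of $F(A)$ and $c\ge1$. A word $w$ of length $n$ traces a path $e_1^{\pm1}\cdots e_n^{\pm1}$ in the Cayley graph of $F(A)/U$. Put $M_i=\prod_{l\le i}(1+e_l)^{\pm1}$ in the free associative ring on the edges, truncated above degree $c$. The fundamental group $U$ of the graph is a free factor of the free group on the edges, and the linear part of $M_i$ determines the end of the corresponding path. By Magnus' theorem on the lower central series of a free group \cite[Chapter 5]{MKS}, the prefixes of $w$ of lengths $i$ and $j$ are therefore equal modulo $\gamma_{c+1}(U)$ if and only if $M_i=M_j$. If we declare the monomials orthonormal, this means that
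$$\langle M_i,M_i\rangle+\langle M_j,M_j\rangle=2\langle M_i,M_j\rangle.$$

Write $(1+e_i)^{\pm1}=\sum_a\alpha_{i,a}e_i^a$, and let $M^{(k)}$ denote the component of degree $k$. For $0\le a,b\le k\le c$ put
$$Z^k_{a,b}(i,j)=\langle M_{i-1}^{(k-a)}e_i^a,\ M_{j-1}^{(k-b)}e_j^b\rangle .$$
These integers have $O(\log n)$ digits, and $\langle M_i,M_j\rangle=\sum\alpha_{i,a}\alpha_{j,b}Z^k_{a,b}(i,j)$. We have $Z^0_{0,0}=1$. If $a,b\ge1$, then $Z^k_{a,b}(i,j)$ is $Z^{k-1}_{a-1,b-1}(i,j)$ when $e_i=e_j$, and is $0$ otherwise. For $k\ge1$ we have $Z^k_{0,b}(1,j)=0$ and
$$Z^k_{0,b}(i,j)=\sum_a\alpha_{i-1,a}Z^k_{a,b}(i-1,j)\qquad(i>1).$$
Finally, $Z^k_{a,b}(i,j)=Z^k_{b,a}(j,i)$.

Store the data for $(i,j)$, $j\le i$, in the $j$-th section of the tape, together with $\langle M_j,M_j\rangle$. Row $i$ is obtained from row $i-1$ in a bounded number of passes, provided we know for which $j\le i$ we have $e_i=e_j$. This is determined by rows $i-1$ and $i$ of the table of equalities of prefixes modulo $U$.

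A free polynilpotent group is reached from $U=F(A)$ by finitely many replacements of $U$ by $\gamma_{c+1}(U)$. For $i=1,\dots,n$ we compute row $i$ at all these levels in turn, keeping two rows at each level. This takes time $\tilde O(n^2)$ and space $\tilde O(n)$. The word $w$ is null exactly when $\langle M_n,M_n\rangle=1$ at the last level. $\Box$

\begin{thebibliography}{99}
\bibitem{Aa} S. Aanderaa, A proof of Higman's embedding theorem using Britton extensions of groups, in: Word Problems, North-Holland, 1973.
\bibitem{BORS} J.-C. Birget, A. Yu. Ol'shanskii, E. Rips, M. V. Sapir, Isoperimetric functions of groups and computational complexity of the word problem, Ann. of Math. 156 (2002), 467--518.
\bibitem{CW} B. Chornomaz, F. Wagner, Quasilinear emulation of Turing machines by $S$-machines, arXiv:2304.07603.
\bibitem{CT} Y. Cornulier, R. Tessera, Metabelian groups with quadratic Dehn function and Baumslag--Solitar groups, arXiv:1003.0148.
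\bibitem{Hi} G. Higman, Subgroups of finitely presented groups, Proc. Roy. Soc. London Ser. A 262 (1961), 455--475.
\bibitem{KO} F. Kir\'aly, H. Oberhauser, Kernels for sequentially ordered data, J. Mach. Learn. Res. 20 (2019).
\bibitem{LT} R. J. Lipton, R. E. Tarjan, A separator theorem for planar graphs, SIAM J. Appl. Math. 36 (1979), 177--189.
\bibitem{LL} M. Li\'skiewicz, K. Lory\'s, Fast simulations of time-bounded one-tape Turing machines by space-bounded ones, SIAM J. Comput. 19 (1990), 511--521.
\bibitem{LS} R. C. Lyndon, P. E. Schupp, Combinatorial Group Theory, Springer, 1977.
\bibitem{MKS} W. Magnus, A. Karrass, D. Solitar, Combinatorial Group Theory, Interscience, 1966.
\bibitem{Ol91} A. Yu. Ol'shanskii, Hyperbolicity of groups with subquadratic isoperimetric inequality, Internat. J. Algebra Comput. 1 (1991), 281--289.
\bibitem{Ol97} A. Yu. Ol'shanskii, On subgroup distortion in finitely presented groups, Sb. Math. 188 (1997), 1617--1664.
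\bibitem{OS} A. Yu. Ol'shanskii, M. V. Sapir, Embeddings of relatively free groups into finitely presented groups, arXiv:math/0005112.
\bibitem{Pa} M. S. Paterson, Tape bounds for time-bounded Turing machines, J. Comput. System Sci. 6 (1972), 116--124.
\bibitem{Sa} A. W. Sale, Metric behaviour of the Magnus embedding, arXiv:1202.5343.
\bibitem{SBR} M. V. Sapir, J.-C. Birget, E. Rips, Isoperimetric and isodiametric functions of groups, Ann. of Math. 156 (2002), 345--466.
\bibitem{Va} S. Vassileva, The Magnus embedding is a quasi-isometry, arXiv:1207.1830.
\bibitem{W1} F. Wagner, Torsion subgroups of groups with quadratic Dehn function, arXiv:2010.05381.
\bibitem{W2} F. Wagner, Quasi-isometric Higman embeddings and the Dehn function, arXiv:2509.17841.
\end{thebibliography}

\end{document}
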